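\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\title{On null controllability for degenerate Laplacians in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the heat equation of a degenerate Laplacian on a planar Lipschitz domain is null controllable, from any open set and in any time, for every weight in the Muckenhoupt class $A_2(\R^2)$. Nothing is assumed about the regularity of the weight or the set where it degenerates, and the cost depends on the weight only through its $A_2$ constant. The result fails for $A_p$ with $p>2$. The proof rests on a three-disc inequality for vector-valued functions and allows real symmetric measurable coefficients.
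\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Since the work of Fabes, Kenig and Serapioni \cite{FKS}, the condition $\omega\in A_2$ has been the standard hypothesis under which $\Delta_\omega=\omega^{-1}\dv(\omega\nabla)$ behaves like the Laplacian. It gives Harnack inequalities and Gaussian bounds for the heat kernel. From the latter, Auscher and Baadi \cite{AB} obtained sharp smoothing estimates for $e^{t\Delta_\omega}$ and for the fractional powers. All these results bound a solution from above, or bound a positive solution from below.

Bounding a sign-changing solution from below is a different matter. The basic question is whether $e^{T\Delta_\omega}f$ is controlled by the values of the solution on a small open set. This is equivalent to null controllability. The usual tools are Carleman estimates, which differentiate the coefficients. In dimension three some regularity is indeed necessary \cite{Fi}. In the plane one can hope to use quasiconformal maps instead, but an $A_2$ weight leads to maps of unbounded distortion. We show that the $A_2$ condition is nevertheless enough.

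\begin{thm}\label{thm:main}
Let $\omega\in A_2(\R^2)$, let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain, and let $\Delta_\omega$ carry Dirichlet or Neumann conditions on $\partial\Omega$. For every nonempty open set $O\subset\Omega$ and every $T>0$, there exists $C=C([\omega]_{A_2},\Omega,O,T)$ such that
\[
\|e^{T\Delta_\omega}f\|_{L^2_\omega(\Omega)}^2\le C\int_0^T\|e^{t\Delta_\omega}f\|^2_{L^2_\omega(O)}\,dt,\qquad f\in L^2_\omega(\Omega).
\]
Equivalently, for every $y_0\in L^2_\omega(\Omega)$ there is $g\in L^2(0,T;L^2_\omega(O))$, of norm at most $C^{1/2}\|y_0\|$, such that the solution of $\partial_ty=\Delta_\omega y+1_Og$, $y(0)=y_0$, vanishes at time $T$.
\end{thm}

The theorem follows from an estimate for low frequencies.

\begin{thm}\label{thm:low}
In the same setting, there exist $a<1$ and $C$, depending on $[\omega]_{A_2}$, $\Omega$ and $O$, with the following property. If $\lambda\ge C$ and $u$ is a sum of eigenfunctions of $-\Delta_\omega$ with eigenvalues at most $\lambda$, then
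\[
\|u\|_{L^2_\omega(\Omega)}\le e^{\lambda^a}\sup_{|t|\le\tau(\lambda)}\|e^{it\Delta_\omega}u\|_{L^2_\omega(O)},\qquad \tau(\lambda)=\frac{C}{\log\lambda\,(\log\log\lambda)^2}.
\]
\end{thm}

What matters is that $\sum_j\tau(2^j)<\infty$. Let us explain where this rate comes from. A spectral window of length $M$ produces a vector function $U$ with $|\Delta_\omega U+VU|\le M|U|$ and $V$ real. We study a Gaussian combination of its components in coordinates adapted to that combination. These are quasisymmetric above a variable scale, although they need not be so below it. We find that smallness $e^{-s}$ propagates when $M\ll s$, even if $V$ is as large as $s^{1+\eps}$. On its own this would give at best $\tau\approx1/\log\lambda$, which is not summable. However, every $A_2$ medium is nearly homogenized at most scales. At such scales we add small plane waves to $U$, and this permits $M=s(\log\log s)^2$.

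The weight condition is shown to be sharp in Section \ref{sec:sharp}. Earlier results and the origin of our tools are discussed in Section \ref{sec:comp}, and operators with coefficients in Section \ref{sec:coef}.

\subsubsection*{\textbf{Notation}}
\begin{itemize}
\item[$\blacklozenge$] The letters $C,c$ denote positive \emph{structural} constants, depending on $[\omega]_{A_2}$, on ellipticity and on fixed ratios of radii. They may change at each occurrence. The exponent $\eps>0$ is chosen last, small compared with all the exponents $c$.
\item[$\blacklozenge$] $B_R=B(0,R)$, $l_Q$ is the side of a square $Q$, and $\eta_r$ is a radial nonnegative mollifier at scale $r$. Areas and the averages $\fint$ refer to Lebesgue measure.
\item[$\blacklozenge$] Our estimates are interior ones. The disc $B_R$ is shrunk by a structural factor finitely many times without mention, and $R$ is taken large enough to allow this.
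\end{itemize}

\section{Preliminaries and basic assumptions}

\subsection{Weights and degenerate operators}
We fix $\omega\in A_2(\R^2)$ and a real symmetric measurable matrix $A$ with $K^{-1}\le A\le K$. We write
\[
\cL=\omega^{-1}\dv(\omega A\nabla),\qquad \omega_B=\fint_B\omega,\qquad \|h\|_B=\Big(\frac1{\omega(B)}\int_B|h|^2\,d\omega\Big)^{1/2}.
\]
We use the $A_\infty$ property, the reverse H\"older inequalities for $\omega^{\pm1}$, and the boundedness of the maximal operator $\mathcal M$ on $L^2_\omega$. The maximal operator of the measure $d\omega$ is denoted by $\mathcal M_\omega$. For discs $B'\subset B$ of radii $r',r$, the $A_2$ condition gives
\begin{equation}\label{eq:A2}
\fint_B|h|\le C\|h\|_B,\qquad r'^2\|h\|_{B'}\le Cr^2\|h\|_B.
\end{equation}
We also use the local theory of $\cL$ from \cite{FKS,HKM}: the Caccioppoli, Harnack and H\"older estimates, the maximum principle, and local boundedness of subsolutions with any positive exponent. As the Sobolev exponent exceeds $4$, a right-hand side $h$ contributes $Cr^2\|h\|_B$ to these estimates, and a potential $V$ with $r^2\|V\|_B$ small is harmless.

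A closed subset of $B$ with one-dimensional Hausdorff content at least $cr$ has $W^{1,1}$-capacity at least $cr$. By \eqref{eq:A2}, its weighted capacity in $2B$ is comparable to that of $B$. Hence a subsolution $z\ge0$ on $2B$ that vanishes on such a set satisfies
\begin{equation}\label{eq:drop}
\sup_Bz\le(1-c)\sup_{2B}z.
\end{equation}

\textbf{In the rest of this section and in Section \ref{sec:key}, $\omega$ and $A$ are smooth and $\omega>0$.} No constant depends on this.

\subsection{Logarithmic potentials}

\begin{lem}\label{lem:pot}
Suppose that $\|\Phi\|_{L^1}+\|\Delta\Phi\|\le\Lambda$ on a disc of unit size, where $\|\Delta\Phi\|$ is the total variation. Then, in the interior,
\[
\|\nabla\Phi\|_{3/2}\le C\Lambda,\qquad\|\nabla\Phi(\cdot+h)-\nabla\Phi\|_1\le C\Lambda|h|\log(2/|h|).
\]
For a disc $D$ of radius $r_D$, let $p_D=\fint_{2D}\nabla\Phi$ and
\[
e(D)=|\Delta\Phi|(2D)+r_D\fint_{2D}|\nabla\Phi-p_D|.
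\]
Then $\Phi(w)-p_D\cdot w$ has $BMO(D)$ norm at most $Ce(D)$. If the discs $2D$ have bounded overlap and $r_D\ge r$, then $\sum e(D)\le C\Lambda\log(2/r)$.
\end{lem}

\begin{proof}
Up to a harmonic function, $\Phi$ is a superposition of the functions $\log|w-w_0|$. For these, the first two bounds are immediate, and $e(D)\le C\min(1,r_D^2/\dist(w_0,D)^2)$. The $BMO$ bound follows from the same decomposition on $2D$.
\end{proof}

\subsection{Coordinates adapted to a function}

\begin{lem}\label{lem:iso}
Let $\varrho>0$ be $1$-Lipschitz. Let $\sigma$ be a symmetric positive matrix field such that $\mathsf K=|\sigma|+|\sigma^{-1}|$ is bounded and $\fint_{B(x,r)}\mathsf K\le C$ for $r\ge\varrho(x)$. For every real $f\in H^1_{\rm loc}$ there is a homeomorphism $w=\Psi(x)$ of the plane, fixing $0$ and $1$, such that
\[
\int\sigma\nabla f\cdot\nabla\zeta\,dx=\int\nabla_wf\cdot\nabla_w\zeta\,dw
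\]
for all test functions $\zeta$. The following hold with constants independent of $\|\mathsf K\|_\infty$.
\begin{enumerate}
\item $|\nabla_w\zeta|^2dw\le C\mathsf K|\nabla\zeta|^2dx$. Moreover $\int_B|\nabla\zeta|\,dx\le Cr\|\nabla_w\zeta\|_{L^2(\Psi(B))}$ for $B=B(x,r)$ with $r\ge\varrho(x)$.
\item $\Psi$ is quasisymmetric at scales at least $c\varrho$.
\item $J(x)=\varrho(x)^{-2}|\Psi(B(x,\varrho(x)))|$ is an $A_\infty$ weight.
\end{enumerate}
\end{lem}

\begin{proof}
Where $\nabla f\neq0$, let $\sigma'$ be the symmetric matrix with $\det\sigma'=1$ and $\sigma'\nabla f=\sigma\nabla f$. Elsewhere put $\sigma'=I$. Then $|\sigma'|=|\sigma'^{-1}|\le C\mathsf K$. Take for $\Psi$ the isothermal coordinates of $\sigma'$ \cite{AIM}. Since $|\nabla_w\zeta|^2dw=\sigma'\nabla\zeta\cdot\nabla\zeta\,dx$, we get (1).

Let $c\varrho(x)\le|x-y|$ and $|x-y'|\le|x-y|$, and suppose that $|\Psi(x)-\Psi(y')|=H|\Psi(x)-\Psi(y)|$ with $H>1$. The logarithmic cutoff between the two radii has energy $2\pi/\log H$. In the variable $x$, it equals $0$ on a continuum joining $x$ to $y$ and $1$ on a continuum joining $y'$ to infinity. Thus (1) gives $H\le C$, and (2) follows by chaining.

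Summing along segments gives $\diam\Psi(B)\le Cr\fint_BJ^{1/2}$ at these scales. Hence $(\fint_BJ)^{1/2}\le C\fint_BJ^{1/2}$. This is trivial on smaller discs, and (3) follows.
\end{proof}

In particular, if a union of discs of radius at least $\varrho$ has small area $t$ in one system of coordinates, it has area at most $Ct^c$ in the other. We use this without comment.

\subsection{Two facts about solutions}

\begin{lem}\label{lem:doubling}
Let $0<\vartheta<1$ and let $\cL v=0$ in $B$, with $0<\osc_Bv\le D\osc_{\vartheta B}v$. Then $\osc_{2B'}v\le C\osc_{B'}v$ whenever $4B'\subset\vartheta B$. Moreover $|v|$ and $|\nabla v|$ are $A_\infty$ weights on $\frac\vartheta8B$, and $\osc_{B'}v\approx r'\fint_{B'}|\nabla v|$ for discs $B'$ of radius $r'$ there. The constants also depend on $D$ and $\vartheta$. The matrix $A$ need only be measurable.
\end{lem}

\begin{proof}
Let $\tilde v$ be the stream function of $\omega A\nabla v$. Apply Lemma \ref{lem:iso} with $\sigma=\omega A/\omega_B$ on $B$, with $\sigma=I$ elsewhere, and with $\varrho$ a small multiple of the radius. Then $v+i\tilde v/\omega_B$ is holomorphic in $w$. By Jensen's formula it has bounded valence on $\vartheta B$.

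The valence does not change when $\omega_B$ is replaced by $\omega_{B'}$. So, in the coordinates attached to $4B'$, $v$ is the real part of a holomorphic function of bounded valence. The oscillation of such a function is doubling, with a constant depending only on the valence \cite[Ch.~2]{Ha}. This proves the first claim. Combined with the Caccioppoli, Poincar\'e and local boundedness estimates, it gives the last claim and reverse H\"older inequalities for $|v|$ and $|\nabla v|$.
\end{proof}

\begin{lem}\label{lem:core}
Let $\mu\ge0$ on $B_2$, and assume that $\mu\ge cr^{C_0}$ on a fixed proportion of every disc of radius $r$ in $B_2$. Let $z\ge0$ be continuous, with $\cL z\ge\mu1_{\{z>0\}}$.
\begin{enumerate}
\item If $z\le cr^{C_0+2}$ on $B(x,2r)$, then $z(x)\le(1-c)\sup_{B(x,2r)}z$.
\item If $\sup_{B_2}z$ is small enough, then $z=0$ on $B_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Testing with a cutoff and using Caccioppoli's inequality, the $\omega$-average of $\mu1_{\{z>0\}}$ on $B(x,r)$ is at most $Cr^{-2}\sup z$. So $z$ vanishes on a fixed proportion of this disc, and \eqref{eq:drop} gives (1). Iterating (1) with geometrically decreasing radii gives (2).
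\end{proof}

As a consequence, a solution $v$ on $4B$ with $|v|\le1$ can be cut off. That is, there is $\tilde v$ supported in $4B$, equal to $v$ on $B$, with $|\tilde v|\le1$ and $|\cL\tilde v|\le Cr^{-2}$. Indeed, take $r=1$ and a cutoff $\chi$ between $2B$ and $3B$, and minimize
\[
\int\big(\tfrac12A\nabla\tilde v\cdot\nabla\tilde v+\Lambda|\tilde v-\chi v|\big)\,d\omega
\]
with zero values on $\partial(4B)$. For large $\Lambda$, part (2) applies to $|\tilde v-v|/\Lambda$ in $2B$ and to $|\tilde v|/\Lambda$ outside $3B$.

\section{Key lemmas}\label{sec:key}

\subsection{Charges on the set where the gradient is small}

\begin{lem}\label{lem:sub}
Let $0<\tau\le1$, and let $v\in C^1$ satisfy $\Delta v\ge\tau$ on $3Q_0$, with $l_{Q_0}\le1$ and $\|\nabla v\|_{L^1(3Q_0)}\le1$. Then $E=\{w\in Q_0:|\nabla v|\le T\}$ has area at most $C(T\tau^{-2}l_{Q_0}^{-4})^c|Q_0|$.
\end{lem}

\begin{proof}
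For dyadic $Q\subset Q_0$, put $a(Q)=\fint_{3Q}|\nabla v|$ and $\Pi(Q)=(a(Q)/l_Q^2)^\gamma$, with $\gamma>0$ small. Note that $a(Q)\ge c\tau l_Q$, and that $\Pi(S)\le16^{j\gamma}\Pi(Q)$ if $S\subset Q$ has depth $j$. We claim that if $l_Q\ge CT/\tau$, then $E\cap Q$ is covered by proper dyadic subsquares with
\[
\sum|S|\Pi(S)\le|Q|\Pi(Q).
\]
Iterating the claim covers $E$ by squares on which $\Pi\ge(c\tau^2/T)^\gamma$, which proves the lemma.

Write $a=a(Q)$ and $b=2^{-30}$. If $\fint_Q|\nabla v|\le ba$, take the sixteen squares of depth two. The four central ones have $\Pi(S)\le(32b)^\gamma\Pi(Q)$. For small $\gamma$ we have $\frac14(32b)^\gamma+\frac34\,256^\gamma\le1$.

Otherwise, let $g_j$ be the dyadic martingale of $\nabla v$ on $Q$. Since $v$ is subharmonic, Lemma \ref{lem:pot} gives $\fint_Q|\nabla v|^{3/2}\le Ca^{3/2}$ and $\fint_Q|\nabla v-g_j|\le Ca2^{-j/2}$. For large $m$, we therefore have $|g_m|>ba/4$ on a proportion $c_0$ of $Q$, with $c_0$ independent of $m$. Take the other squares of depth $m$, together with the squares of depth $j>m$ on which $|g_j-g_{j-1}|>a2^{-j/4}$. Outside these squares $|\nabla v|\ge ba/8>T$. The sum in the claim is at most $|Q|\Pi(Q)$ times
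\[
(1-c_0)16^{m\gamma}+C\sum_{j>m}2^{-j/4}16^{j\gamma}.
\]
This is at most $1$ if $m$ is large and then $\gamma$ is small.
\end{proof}

\begin{lem}\label{lem:X}
Let $p>1$, $T<1$ and $\nu,\beta\ge0$. Suppose that, on a disc of unit size,
\[
\|\Phi\|_1+\|\Delta\Phi\|+\|\nu\|+\|\beta\|_p\le\Lambda,\qquad\int_{\{\beta>0\}}|\nabla\Phi|\le T\Lambda,
\]
and that
\[
\int\Phi\Delta\chi\ge-\int\chi\,d\nu-\int\chi\beta-T\Lambda\|\chi\|_{C^2}
\]
for all test functions $\chi\ge0$. Then, in the interior, the last inequality holds without the term in $\beta$, with $T$ replaced by $CT^c$. Here $C$ and $c$ depend on $p$.
\end{lem}

\begin{proof}
First let $\psi$ be smooth on a closed disc $D$ of radius at most $1$, with $\int_D(|\nabla\psi|+|\Delta\psi|)\le1$. We show that
\begin{equation}\label{eq:obst}
\int_{D\cap\{|\nabla\psi|\le t\}}\min(1,(\Delta\psi)^-)\le\int_D(\Delta\psi)^++Ct^c.
\end{equation}
Let $\tau=t^{1/4}$. Let $\psi+z$ be the least majorant of $\psi$ with the same boundary values and with Laplacian at most $-\tau$. By the theory of the obstacle problem, $z\in C^1$ and $\Delta z=-(\Delta\psi+\tau)1_{\{z>0\}}$. As $z\ge0$ vanishes on $\partial D$, we have $\int\Delta z\le0$. Hence
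\[
\int_{\{z>0\}}(\Delta\psi)^-\le\int_D(\Delta\psi)^++\pi\tau.
\]
On $\{z=0\}$ we have $\nabla\psi=\nabla(\psi+z)$. Apply Lemma \ref{lem:sub} to a multiple of $-(\psi+z)$ on squares of side $t^{1/16}$, discarding a boundary layer. It shows that $\{z=0,\ |\nabla\psi|\le t\}$ has area at most $Ct^c$. This proves \eqref{eq:obst}.

Now take $\Lambda=1$, $r=T^{1/8}$ and $\psi=\Phi*\eta_r$. Then $\Delta\psi\ge-\nu*\eta_r-\beta*\eta_r-CT^{1/2}$. Lemma \ref{lem:pot} and H\"older's inequality give
\[
\int(\beta*\eta_r)\min(1,|\nabla\psi|)\le CT^c.
\]
So there are $t=T^{c'}$ and $\Lambda_0=t^{-c''}$, with $c''$ as small as we wish, such that $\beta*\eta_r\le\Lambda_01_{\{|\nabla\psi|\le t\}}$ up to an error $CT^c$ in $L^1$. Applying \eqref{eq:obst} to $\psi/(C\Lambda_0)$ yields
\[
\int_D\Delta\psi\ge-\int_D\nu*\eta_r-CT^c
\]
for every disc $D$. Average this against $\chi$ over discs whose radius is a small power of $T$.
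\end{proof}

\subsection{Gaussian combinations and their nodal cells}\label{sec:cells}
Let $U$ be a smooth map from $B_R$ to a Euclidean space, with
\[
W=|U|>0,\qquad|\cL U|\le C\lambda W.
\]
Let $M\le\lambda$, and let $\ell$ be a length such that $\lambda\ell^2$ is small. Denote by $r_W(x)$ the largest $r\le\ell$ such that $\sup W\le C_1^2\inf W$ on $B(x,r)$, where $C_1$ is a large constant.

Choose discs $B_i=B(x_i,r_i)$ with $r_i=r_W(x_i)/1000$, such that the $\frac12B_i$ cover and the $4B_i$ have bounded overlap. Let $v_i$ be the solution in $100B_i$ with nonconstant affine boundary values. By boundary continuity, Lemma \ref{lem:doubling} applies to it. We normalize it so that $|v_i|\le1$ and $\osc_{B_i}v_i\approx1$. Cut off $1$ and $v_i$ as after Lemma \ref{lem:core}, and multiply them by $Mr_i^2W(x_i)$. We call the vector $U'$ of all these functions the \emph{noise}. It satisfies $|\cL U'|+\lambda|U'|\le CMW$.

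A \emph{field} is a smooth vector $\cU=(U,U',U'')$, where $U''$ may be absent, such that
\begin{equation}\label{eq:field}
|\cL\cU+V\cU|\le M\Gamma W,\quad|V|\le\lambda,\quad\|\Gamma\|_q\le C,\quad|\cU(x)|\le C\sup_{B(x,\ell)}W.
\end{equation}
Here $V$ is real, $\Gamma\ge1$, and $q$ is a large structural exponent. The functions that we obtain by minimization lie in $W^{2,p}$ for all $p<\infty$. We mollify them where they are not smooth and absorb the error in $\Gamma$.

A \emph{sample} is $u=\xi\cdot\cU$, where $\xi$ is a standard Gaussian vector. Put
\[
h=\cL u+Vu,\qquad\Gamma'=\big(\mathcal M_\omega(h/MW)^2\big)^{1/2},\qquad\Gamma_*=(\mathcal M_\omega\Gamma^2)^{1/2}.
\]
Since $\cU\ne0$, the set $Z=\{u=0\}$ is almost surely a union of disjoint smooth curves on which $\nabla u\neq0$.

Let $r(x)$ be the supremum of the $r\le\min(\ell,\dist(x,Z)/100)$ such that $r'^2\|h/u\|_{B'}<c_0$ for every disc $B'\subset B(x,r)$ of radius $r'$. Here $c_0$ is small. The function $r$ is $1$-Lipschitz. The \emph{cells} are the maximal dyadic squares $S$ with $10l_S\le\inf_Sr$. On a cell we have $10l_S\le r\le23l_S$, and $|u|$ is comparable to a constant on $5S$ by Harnack's inequality. Set
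\[
\pi(S)=l_S^2\|h/u\|_S,\qquad\pi^*(S)=\min\Big(1,\frac{l_S^2M\inf_S\Gamma'\,\sup_SW}{\sup_S|u|}\Big).
\]
Then $\pi(S)\le Cc_0$ and $\pi(S)\le C\pi^*(S)$.

\begin{lem}\label{lem:count}
There are measures $\nu_S$, supported in $4S$ and of mass at least $c\pi^*(S)^2$, such that $\E\sum_S\nu_S\le M\mathsf D\,dx$ with $\|\mathsf D\|_8\le C$.
\end{lem}

\begin{proof}
Fix a dyadic square $S$ of side $l$. Let $x_S$ maximize $W$ on $S$, let $y\in3S$, and put $b=l^2M\inf_{4S}\Gamma_*\,W(x_S)$. Let $\sigma$ be the conditional standard deviation of $u(y)$ given $u(x_S)$. Represent these two variables by independent standard Gaussians $X_1,X_2$, with $u(x_S)=|\cU(x_S)|X_1$. Conditionally on them, $\inf_S\Gamma'^2$ has mean at most $C(1+|X|^2)\inf_{4S}\Gamma_*^2$. So the conditional mean of $\pi^*(S)^21_{\{S\text{ is a cell}\}}$ is at most
\[
C(1+|X|^2)\min(1,b/|u(x_S)|)^{3/2}\min(1,b/|u(y)|)^{1/2}.
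\]
Integrating in $X_2$ and then in $X_1$ gives
\begin{equation}\label{eq:small}
\E\big[\pi^*(S)^2;\ S\text{ is a cell}\big]\le CMl^2\inf_{4S}\Gamma_*\,\min(1,b/\sigma)^{1/2}.
\end{equation}
Discarding components of $\cU$ can only decrease $\sigma$.

Call a cell \emph{small} if $r_W>l/2$ somewhere on $3S$. For such a cell, spread the mass $\pi^*(S)^2$ uniformly on $\{x\in4S:r_W(x)\ge l/4\}$. If $4S\subset B_i$, the noise allows us to choose $y$ with $\sigma\ge cMr_i^2W(x_i)\osc_Sv_i$. By Lemma \ref{lem:doubling},
\begin{equation}\label{eq:noise}
\min(1,b/\sigma)\le C\Gamma_*(x)\Gamma_1(x)\,l/r_W(x),\qquad x\in4S,
\end{equation}
where $\Gamma_1\ge1$ and $\int\Gamma_1^c\le C$. Summing over $l\le4r_W(x)$, the small cells contribute a density at most $CM\Gamma_*\log(2\Gamma_*\Gamma_1)$.

Call the other cells \emph{large}. Local boundedness gives $\sup_SW\le C\fint_{2S}W$, so we may take
\begin{equation}\label{eq:large}
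\nu_S=M\Gamma'\frac W{|u|}1_{3S}\,dx.
\end{equation}
The squares $3S$ have bounded overlap. Given $x$ with $r_W(x)<\ell$, choose a nonrandom point $y$ with $|y-x|\le r_W(x)$ and $W(y)/W(x)\notin(C_1^{-1},C_1)$. If $x\in3S$ for a large cell, then $C_H^{-1}\le|u(y)/u(x)|\le C_H$, where $C_H$ is the Harnack constant. Call this event $F$.

Condition on the contributions of $U'$ and $U''$ to $u(x)$ and $u(y)$. Then $u(x)$ has density at most $1/W(x)$, and $u(y)=\gamma u(x)+Y$ with $Y$ independent of $u(x)$. If $|\gamma|\notin[(2C_H)^{-1},2C_H]$, then $F$ forces $|u(x)|\approx|Y|$. Otherwise, for large $C_1$, we must have $W(y)\ge C_1W(x)$ and $\operatorname{Var}Y\ge W(x)^2$. Then $F$ has conditional probability at most $C|u(x)|/W(x)$ given $u(x)$. In both cases $\E[W(x)/|u(x)|;F]\le C$.

After conditioning on the four Gaussian variables involved, the factor $\Gamma'(x)$ costs $\Gamma_*(x)$ times a polynomial in these variables, plus the mean of a maximal function with bounded $L^{10}$ norm. The polynomial is absorbed by the Gaussian densities. This proves the lemma.
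\end{proof}

Call a cell \emph{wide} if $l_S\ge\ell/100$.

\begin{lem}\label{lem:gauge}
There are a finite family $\mathcal K$ of cells and $\varphi\in H^1$, with $\frac12\le\varphi\le2$, such that $f=u/\varphi$ satisfies
\[
\dv(\omega\varphi^2A\nabla f)=0\ \text{ outside }\bigcup_{S\in\mathcal K}S,\qquad l_S\|\nabla\log|f|\|_{2S}\le C\ \text{ for }S\in\mathcal K.
\]
Each $S\in\mathcal K$ that is not wide can be assigned a total amount $c$ of the masses $\pi^*(S')^2$ of cells within distance $Cl_S$, with no mass used more than $C$ times. If the domain has radius at most $C\ell$, then $\mathcal K$ can be chosen so that this applies to all its cells.
\end{lem}

\begin{proof}
Call $S$ a \emph{source} if $\pi(S)\ge c_1$, where $c_1\ll c_0$. Call $S$ \emph{loose} if $Z$ contains no arc of diameter $l_S$ within distance $10^4l_S$ of $S$.

\smallskip\noindent\textbf{Step 1.} Suppose that $r(x)<\min(\ell,\dist(x,Z)/100)$. We claim that there is a source within distance $3r(x)$ of $x$. Some disc $B'\subset B(x,1.1r(x))$ has $r'^2\|h/u\|_{B'}\ge c_0$. If $r\ge r'/10$ on $B'$, then $B'$ meets boundedly many cells, and one of them is a source. If not, we repeat the argument at a point of $B'$ where $r<r'/10$. The process stays away from $Z$, so it stops.

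Next, every closed nodal curve of diameter at most $\ell$ encloses a source. Otherwise an innermost such curve bounds a simply connected nodal domain $G$ in which $r=\dist(\cdot,Z)/100$. For $\zeta=u1_G$ and cells $S\subset G$, the Harnack and Poincar\'e inequalities give $\sup_S|\zeta|\le Cl_S\inf_S\mathcal M(\nabla\zeta)$. Hence
\[
\int A\nabla\zeta\cdot\nabla\zeta\,d\omega\le\int_G(\lambda+|h/u|)\zeta^2\,d\omega\le C(\lambda\ell^2+c_0)\int|\nabla\zeta|^2\,d\omega,
\]
which is absurd.

\smallskip\noindent\textbf{Step 2.} Let $S$ be loose and not wide, with side $l$. By Step 1 there is a source $S'$, with center $x'$, within distance $2400l$. If $l_{S'}\ge l$, we assign its mass to $S$.

Suppose next that another source has its center in $B(x',10l)\setminus B(x',l)$. Choose nested maximal $2^j$-separated nets in the finite set of centers of sources. Then some center within distance $Cl$ leaves the nets at a scale comparable to $l$. We assign its mass to $S$.

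In the remaining case, put $B=B(x',5l)$. By Step 1, $u$ has no zeros within distance $2l$ of $\partial B$, and $r\approx l$ on $\partial B$. Thus $|u|$ is comparable to a constant $m$ on $\partial B$. If $l^2\|h\|_B/m$ were very small, the maximum principle would give $|u|\approx m$ in $B$. By \eqref{eq:A2}, $S'$ would then not be a source. So $m\le Cl^2\|h\|_B$. As $\sup_BW\le2\sup_{\partial B}W$, the cell containing a maximum point of $W$ on $\partial B$ has $\pi^*\ge c$. Its side is comparable to $l$, and we assign its mass to $S$.

\smallskip\noindent\textbf{Step 3.} Let $\alpha>0$ be the exponent in \eqref{eq:hit} below, and put
\[
\hat\pi(S)^2=\sum_{\dist(S',S)\le10^6l_S}(l_{S'}/l_S)^{\alpha/2}\pi(S')^2.
\]
Let $\mathcal K$ consist of the loose cells and the cells with $\hat\pi\ge c_2$, where $c_2$ is small. The latter have the assignment property, because the weights form a geometric series.

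Let $Z^*$ be the union of $Z$, the closed cells of $\mathcal K$ and the boundary of the domain. Within distance $10^4l_S$ of each cell $S$, it contains a continuum of diameter $l_S$. By a Vitali covering along a segment, $Z^*\cap B(x,Cr)$ has content at least $cr$ whenever $x\in S$ and $r\ge l_S$.

Let $p_S$ be the equilibrium potential of $S$ in the complement of $Z^*$. Iterating \eqref{eq:drop} on annuli around $S$ gives the first of the bounds
\begin{equation}\label{eq:hit}
p_S(x)\le C\big(l_S/\dist(x,S)\big)^\alpha,\qquad\sum_{l_S=r}p_S\le C.
\end{equation}
The exponent $\alpha$ depends only on the content bound. For the second, the sum is at most a multiple of the Green potential $z$ of $r^{-2}\sum_{l_S=r}1_S$. This potential attains its maximum on one of these cells, so \eqref{eq:drop} gives $\sup z\le C+(1-c)\sup z$. In the same way, the potential of $|h/u|1_S$ is at most $C\pi(S)p_S$.

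Now let $z$ be the Green potential of a truncation of $\lambda+|h/u|$, and let $x\in S\notin\mathcal K$. We split $z$ on $B(x,10^5l_S)$ into a solution and a local potential. By \eqref{eq:drop}, \eqref{eq:hit} and the Cauchy--Schwarz inequality on each generation,
\[
z(x)\le(1-c)\sup z+C\lambda\ell^2+C\hat\pi(S).
\]
Hence $\sup z\le1/4$, uniformly in the truncation. A Neumann series gives $\varphi$ with $\varphi=1$ on $Z^*$, $\cL\varphi=(\cL u/u)\varphi$ off $Z^*$, and $|\varphi-1|\le1/3$. It belongs to $H^1$ by Hardy's inequality, since $Z$ is smooth.

The field $\omega A(\varphi\nabla u-u\nabla\varphi)=\omega\varphi^2A\nabla f$ is divergence free off $Z^*$. It is also divergence free across $Z$, because $u$ is Lipschitz and vanishes there. The bound on $2S$ is Caccioppoli's inequality for $u$ and $\varphi-1$. Finally, if the domain has radius at most $C\ell$, its boundary provides the continuum needed for wide cells, so these need not be included on account of being loose.
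\end{proof}

\begin{cor}\label{cor:lower}
Let $B$ have radius $r$, with $\lambda r^2$ sufficiently small. Suppose that $|\cL U|\le\lambda W$ and $\sup_{C_0B}W\le C\sup_BW$, where $C_0$ is large. Then $W\ge c(r'/r)^C\sup_BW$ on a fixed proportion of every disc $B'\subset B$ of radius $r'$. Moreover
\[
|\{x\in B:W(x)\le t\sup_BW\}|\le Ct^c|B|.
\]
\end{cor}

\begin{proof}
Rescale to $r=1$, and take $\ell=1$, $V=0$ and $M=\lambda$. By Lemma \ref{lem:count}, $\mathcal K$ is empty with probability close to one. We may also require that $\sup_B|u|\approx\sup_{C_0B/2}|u|\approx\sup_BW$ and $\int|u/W|^2\le C$. Lemma \ref{lem:doubling} applies to $f$, unless $f$ is comparable to a constant near $B$. In both cases $|u|\approx|f|$ is an $A_\infty$ weight on $B$. The two claims follow from Chebyshev's inequality for $|u|/W$.
\end{proof}

\subsection{The logarithm of $W$ is almost subharmonic}
Let $N$ be large, and set
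\[
\lambda=N^{1+\eps},\quad N^{1-\eps}\le M\le\lambda,\quad\ell=N^{-1/2-2\eps},\quad\ell_0=N^{-1/2+\eps}.
\]
Assume that $W\le2$ on $B_R$ and $\sup_{B_1}W\ge e^{-N}$. Put $\mathfrak w(x)=\log\sup_{B(x,10\ell_0)}W$ and
\[
\mathsf S(x)=1+\sum_{2^{-j}\le1}\ \sup_{|y-x|\le C2^{-j},\ r\approx2^{-j}}\big|r\nabla_{y,r}(\eta_r*\log\omega)(y)\big|^2.
\]
Since $\log\omega\in BMO$, Littlewood--Paley theory bounds $\mathsf S$ in $L^p(B_R)$ for every $p<\infty$. Define
\[
\nu=\mathsf S\sum_S\nu_S+N^{1-2\eps}dx.
\]
Then $\E\nu\le M\mathsf D\,dx$ for a new function $\mathsf D$ with $\|\mathsf D\|_4\le C$.

\begin{prop}\label{prop:profile}
With probability at least $9/10$, there exist a map $\Psi$ as in Lemma \ref{lem:iso}, with $\varrho\le\ell_0$, and a smooth function $\Phi(w)$, with the following properties.
\begin{enumerate}
\item $\|\Phi\|_1+\|\Delta\Phi\|_1\le C(N+M)$, and for test functions $\chi\ge0$,
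\[
\int\Phi\Delta\chi\ge-C\int\chi\circ\Psi\,d\nu-N^{1-c}\|\chi\|_{C^2}.
\]
\item $\Phi(\Psi(x))\le\log\sup_{B(x,N^{-c})}W+N^{1-c}$, and $\|\mathfrak w-\Phi\circ\Psi\|_{q}\le N^{1-c}$.
\item If $t\ge N^{-c}$ and the disc of center $\Psi(x)$ and radius $t$ lies in $\Psi(B(x,r))$, then
\[
\log W(x)\le(\Phi*\eta_t)(\Psi(x))+X(x,r).
\]
Here $X(x,r)\ge0$ is a random variable with
\[
\E X(x,r)\le CMr^2\Big(\fint_{B(x,2r)}\mathsf D^2\Big)^{1/2}+N^{1-c}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For each dyadic square $Q$ of side about $\ell_0$, let $x_Q$ maximize $W$ on $Q$. With the required probability, $\|\nu\|\le CM$ and the following hold for all such $Q$:
\begin{equation}\label{eq:generic}
\sup_{2Q}|u|\le N^C\sup_{3Q}W,\qquad\max_{|x-x_Q|=r}|u|\ge N^{-C}W(x_Q)\ \text{ for half of the radii }r\le\ell.
\end{equation}
The second bound uses the maximum principle for $W$. Put $\Lambda=N^{1+20\eps}$.

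\smallskip\noindent\textbf{Step 1: coordinates.} Take $f,\varphi,\mathcal K$ from Lemma \ref{lem:gauge}. Let
\[
\varrho(x)=\min\Big(\ell_0,\min_{S\in\mathcal K}\big(l_S+\dist(x,S)\big)\Big),\qquad\log\bar\omega(x)=(\eta_{\varrho(x)}*\log\omega)(x).
\]
The $A_2$ condition gives $\bar\omega\approx\omega_B$ on $B=B(x,\varrho(x)/2)$. So Lemma \ref{lem:iso} applies to $f$ and $\sigma=(\omega/\bar\omega)\varphi^2A$, extended by $I$. In the variable $w$, outside the images of the cells of $\mathcal K$,
\[
\Delta f+\mathbf d\cdot\nabla f=0,\qquad\mathbf d=\nabla_w\log\bar\omega.
\]
We estimate $|\mathbf d|^2dw$ by Lemma \ref{lem:iso}(1), on the Whitney squares associated with $\varrho$. Those of side about $\ell_0$ contribute at most $C$ each, which is accounted for by the term $N^{1-2\eps}dx$ in $\nu$. The chain of smaller squares around a cell $S\in\mathcal K$ contributes at most $C\inf_{CS}\mathsf S$. If $S$ is wide, it also contributes at most $C\log N$.

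\smallskip\noindent\textbf{Step 2: a differential inequality.} For $S\in\mathcal K$, let $w_S\in\Psi(S)$ and $t_S=\diam\Psi(S)$. Put
\[
b^2=1+\sum_{S\in\mathcal K}\frac{t_S^2}{(t_S^2+|w-w_S|^2)^2}.
\]
Then $\Delta\log b\ge-4b^2$ and $\|\nabla\log b\|_1\le C\Lambda^{1/2}$. Choose a cutoff $\chi_0$ that vanishes near the sets $\Psi(S)$, equals $1$ off the sets $\Psi(2S)$, and satisfies $|\nabla\chi_0|\le Cb$. Set
\[
G=\chi_0\partial_wf,\qquad y=\log\frac{|G|}{b|f|},\qquad\phi=\log(b|f|)+F(y),
\]
where $F=0$ on $(-\infty,0]$ and $F''=1_{[0,1]}$. Thus $e^\phi\approx|G|+b|f|$ and $\phi\ge\log|f|$. Near the nodal set, $\phi=\log|G|-\frac12$.

Where $G\ne0$ we have $\Delta\log|G|=\dv\mathbf b$, with $\mathbf b=2\bar\partial G/G$ viewed as a vector. Put $\mathbf B=F'\mathbf b+(1-F')\nabla\log|f|$. The chain rule gives
\[
\Delta\phi-\dv\mathbf B=F''\nabla y\cdot(\nabla y-\mathbf b+\nabla\log|f|)+(1-F')\Delta\log b.
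\]
Consequently
\begin{equation}\label{eq:ineq}
\Delta\phi\ge\dv\mathbf B-C\mathfrak m,\qquad|\mathbf B|^2\le C\mathfrak m,
\end{equation}
where
\[
\mathfrak m=b^2+|\mathbf d|^2+\sum_{S\in\mathcal K}|\nabla\log|f||^21_{\Psi(2S)}.
\]
Each term of the two sums over $\mathcal K$ has integral at most $C$. So $\int\mathfrak m\le N^{1+5\eps}$. Moving masses a distance $N^{-c}$, we also obtain
\begin{equation}\label{eq:split}
\int\chi\mathfrak m\le C\int\chi\circ\Psi\,d\nu+\int\chi\beta+N^{1-c}\|\chi\|_{C^1},\qquad\beta=C\log N\sum_{S\in\mathcal K\text{ wide}}\frac{1_{\Psi(S)}}{|\Psi(S)|}.
\end{equation}
Since $J\in A_\infty$, we have $\|\beta\|_p\le\Lambda$ for some $p>1$.

\smallskip\noindent\textbf{Step 3: comparison of $\phi$ with $W$.} Caccioppoli's inequality in $w$ gives $\int_{\Psi(Q)}e^{2\phi}\le C\Lambda\sup_{2Q}f^2$. By Jensen's inequality and \eqref{eq:generic},
\begin{equation}\label{eq:below}
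\fint_{\Psi(Q)}\phi\le\log\sup_{3Q}W+C\log N.
\end{equation}

For the converse, let $D$ have center $\Psi(x_Q)$ and radius $2t$, with $t\ge N^{-c}$. By \eqref{eq:ineq}, $\phi\le\phi*\eta_t+\zeta_1+\zeta_2$ on $\frac12D$. Here $\zeta_1$ is the Green potential of $C\mathfrak m1_D$ in $2D$, and $\zeta_2$ is supported in $2D$ with $\|\nabla\zeta_2\|_2\le C\Lambda^{1/2}$. Let
\[
T=N^{10\eps}\Big(\Lambda^{1/2}+\int_D\mathfrak m\Big),\qquad\zeta=\min(\zeta_1,T)+|\zeta_2|.
\]
Then $\|\nabla_w\zeta\|_2\le CN^{-5\eps}T$. We return to the variable $x$ by Lemma \ref{lem:iso}(1), summing over the scales between $\ell_0$ and $1$. As $\ell_0/\ell=N^{3\eps}$, Sobolev's inequality gives
\[
\fint_{B(x_Q,\ell)}(\zeta+\ell|\nabla\zeta|)\le N^{-\eps}T.
\]
So $\zeta<T$ on most circles of center $x_Q$ and radius at most $\ell$. By \eqref{eq:generic},
\begin{equation}\label{eq:above}
\log\sup_QW\le\sup_{\Psi(3Q)}\phi*\eta_t+2T.
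\end{equation}
With $t\approx1$, this bounds one average of $\phi$ from below. Together with \eqref{eq:ineq} and the bound on $\int e^{2\phi}$, it follows that $\|\phi\|_1+\|\nabla\phi\|_1+\|\Delta\phi-\dv\mathbf B\|\le C\Lambda$.

\smallskip\noindent\textbf{Step 4: removal of the wide cells.} On $\{\beta>0\}$ we have $\phi=\log(b|f|)$, so $\int_{\{\beta>0\}}|\nabla\phi|\le C\Lambda^{1/2}$. Subtract from $\phi$ the potential of $\dv\mathbf B$, whose $H^1$ norm is at most $C\Lambda^{1/2}$. Then Lemma \ref{lem:X} and \eqref{eq:split} give the inequality in (1) for $\phi$.

Let $\Phi=\phi*\eta_{t_1}$, where $t_1$ is a small negative power of $N$. It satisfies the same inequality, and also
\begin{equation}\label{eq:pointwise}
\Delta\Phi\ge-C(\Psi_*\nu)*\eta_{t_1}-N^{1-c}.
\end{equation}
Moreover $\|\phi-\Phi\|_1\le N^{1-c}$, and $\Phi$ oscillates by at most $N^{1-c}$ on each set $\Psi(CQ)$. A disc of radius $Ct_1$ meets the images of at most $N^{1-c}$ wide cells. So \eqref{eq:above} and \eqref{eq:split} give
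\begin{equation}\label{eq:above2}
\mathfrak w(x)\le\Phi(\Psi(x))+N^{1-c}+CN^{10\eps}\nu(B(x,N^{-c})).
\end{equation}
Now (2) follows from \eqref{eq:below} and \eqref{eq:above2}, by interpolation with the bound $C\Lambda\log N$ for $|\mathfrak w|$ and $|\Phi|$. Assertion (3) follows from \eqref{eq:above2} and \eqref{eq:pointwise}, with
\[
X(x,r)=C\int_{B(x,2r)}\log\frac{4r}{|x-x'|}\,d\nu(x')+CN^{10\eps}\nu(B(x,N^{-c}))+N^{1-c}.
\]
Finally, use (3) at a maximum point of $W$ on $B_1$, with $t\approx1$. Together with (2) and \eqref{eq:pointwise}, it gives the norm bounds in (1).
\end{proof}

Put $\mathsf n_a(Q)=\log(\sup_{aQ}W/\sup_QW)$. Fix $R_0$ so large that the proposition, applied on $R_0Q$, gives its conclusions on a neighborhood of $Q$.

\begin{cor}\label{cor:index}
Given boundedly many dyadic scales $r\in[N^{-c},1]$, the sample can be chosen so that the following holds for each of them. Let $E=(N+M)r^{3/2}$. For $x$ outside a set of area $Cr^c$, the dyadic square $Q\ni x$ of side $r$ satisfies
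\[
cg-E\le\mathsf n_3(Q)\le\mathsf n_{R_0}(Q)\le Cg+E,\qquad g=|\nabla\Phi(\Psi(x))|\diam\Psi(Q).
\]
Moreover $\nabla\Phi(\Psi(x))$ is within $E/\diam\Psi(Q)$ of a vector depending only on $Q$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:pot} to discs $D\supset\Psi(2R_0Q)$ of comparable size. Apply (3) at the maximum points of $W$ on $Q$ and on $R_0Q$, which are not random. By Chebyshev's inequality, $e(D)$ and the two variables $X$ are at most $(N+M)r^{7/4}$ for all but a proportion $Cr^{1/5}$ of the squares. On the remaining squares, $\Phi$ may be replaced by an affine function. Then (3) bounds the suprema of $\log W$ from above, and (2) bounds them from below. Quasisymmetry gives the result.
\end{proof}

\section{A three-disc inequality}

\subsection{Homogenized scales}
For a dyadic square $Q$, let $X_Q$ solve $\cL X_Q=0$ with $X_Q=x$ on $\partial Q$, and put $\mathbf a(Q)=\fint_Q\omega A\nabla X_Q$. The quadratic form of this symmetric matrix is the least mean energy with linear boundary values. Hence $\mathbf a(Q)\approx\omega_QI$, and $\mathbf a(Q)$ is at most the mean of its values on the children of $Q$. Let $\mathbf a_j$ be the corresponding step function at generation $j$.

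Given a large number $s$, let $d$ be the integer part of $\frac14\log_2\log s$, and put
\[
H=\log\log s.
\]
A square $Q$ of generation $j$ is \emph{good} if $\fint_Q|\mathbf a_{j+d}-\mathbf a(Q)|\le2^{-d}\omega_Q$. We say that $\cL$ is \emph{homogeneous at frequency $s$} if, for every $j$ with $|j-\log_2s|\le H^2$, the squares of generation $j$ that meet $B_R$ and are not good have total area at most $(\log s)^{-c_*}$. Here $c_*$ is a small structural constant, and any translate of the dyadic grid may be used.

\begin{lem}\label{lem:hom}
\begin{enumerate}
\item For large $\lambda$, $\cL$ is homogeneous at all but $C(\log\lambda)^{4/5}$ of the frequencies $s=2^j\in[\lambda^{1/2},\lambda]$.
\item Let $Q$ be good, with $l_Q=\omega_Q=1$. For smooth $F$, put $\tilde F=F+(X_Q-x)\cdot\nabla F$. Then
\[
\|\tilde F-F\|_Q+\|\dv(\omega A\nabla\tilde F)-\dv(\mathbf a(Q)\nabla F)\|_{(H^1_{0,\omega}(Q))^*}\le C2^{-cd}\|F\|_{C^3}.
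\]
\end{enumerate}
\end{lem}

\begin{proof}
Normalize $\omega_{B_R}=1$. For a unit vector $e$, the sequence $Y_j=e\cdot\mathbf a_je$ is a submartingale. It is bounded in $L^p$ for some $p>1$, by the reverse H\"older inequality. Strict convexity gives
\[
\sum_j\int Y_j^p\min\big(|Y_{j+d}/Y_j-1|^2,|Y_{j+d}/Y_j-1|\big)\le Cd.
\]
Thus, except for $Cd4^d(\log s)^{1/4}$ generations, the integral of $|\mathbf a_j|^p$ over the squares that are not good is at most $(\log s)^{-1/4}$. As $\int|\mathbf a_j|^{-1}\le C$, their area is then at most $(\log s)^{-c_*}$. Each exceptional generation affects $CH^2$ frequencies, and $d$ takes at most two values. This proves (1).

For (2), let $X'$ equal $X_{Q'}$ on each subsquare $Q'$ of depth $d$. By orthogonality,
\[
\|\nabla X_Q-\nabla X'\|_Q^2\le C\operatorname{tr}\fint_Q(\mathbf a_{j+d}-\mathbf a(Q))\le C2^{-d}.
\]
Poincar\'e's inequality then gives $\|X_Q-x\|_Q\le C2^{-d/2}$. The field $\omega A\nabla X'-\mathbf a_{j+d}$ has mean zero on each $Q'$. Also $\int_Q|\mathbf a_{j+d}-\mathbf a(Q)|^2\omega^{-1}\le C2^{-cd}$, by the higher integrability of $\omega^{\pm1}$. So $\omega A\nabla X_Q-\mathbf a(Q)$ has dual norm at most $C2^{-cd}$. We conclude from the identity
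\[
\dv(\omega A\nabla\tilde F)=\omega A\nabla X_Q:\nabla^2F+\dv\big(\omega A\nabla^2F\,(X_Q-x)\big).\qedhere
\]
\end{proof}

We use (2) on discs of radius $r$ in $Q$, in two ways. First, a function that is harmonic for $\mathbf a(Q)$ is uniformly close to a solution of $\cL$. Second, testing against $\tilde F$ shows that a mollified solution of $\cL$ is almost harmonic for $\mathbf a(Q)$. By H\"older continuity, the relative errors are at most $Cr^{-C}2^{-cd}$, where $r$ is the smallest scale involved.

\begin{thm}\label{thm:three}
Given $R_1\ge1$, there exist $R$ and $\eps,\theta>0$ such that the following holds for large $s$, with $\omega$ and $A$ merely measurable. Let $U_0$ be a real vector-valued function of finite energy on $B_R$, and let $V_0$ be real, with
\[
|\cL U_0+V_0U_0|\le M|U_0|+e^{-s},\qquad|V_0|\le s^{1+\eps},\qquad|U_0|\le1.
\]
Assume that either
\begin{enumerate}
\item[(a)] $M=s/H$, or
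\item[(b)] $M=sH^2$ and $\cL$ is homogeneous at frequency $s$.
\end{enumerate}
If $|U_0|\le e^{-s}$ on $B_1$, then $|U_0|\le e^{-\theta s}$ on $B_{R_1}$. The constants do not depend on the number of components.
\end{thm}

\subsection{Proof of Theorem \ref{thm:three}}
Mollify $\omega$, $\omega A$, $V_0$ and the bounded function $\cL U_0$, and solve the Dirichlet problem on a slightly smaller disc with the boundary values of $U_0$. The structural constants stay bounded. The solutions converge uniformly, and the matrices $\mathbf a(Q)$ converge. So we may assume that everything is smooth, at the cost of a harmless factor $2$ in the hypotheses.

Let $\lambda=s^{1+\eps}$, $U=(U_0,e^{-\varsigma})$ and $W=|U|$. By averaging over $\varsigma\in[s/4,s/2]$, we may assume that
\begin{equation}\label{eq:floor}
\int\big(|U_0|e^{-\varsigma}/W^2\big)^q\le C/s.
\end{equation}
Suppose that $|\cL U''|\le CMW$, and put $V=V_0|U_0|^2/|\cU|^2$. A direct computation gives the first inequality of \eqref{eq:field} with
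\begin{equation}\label{eq:Gamma}
\Gamma=C+\frac{C\lambda}M\Big(\frac{|U_0|e^{-\varsigma}}{W^2}+\min\Big(1,\frac{|U''|}W\Big)\Big).
\end{equation}
In particular $(U,U')$ is a field, and Proposition \ref{prop:profile} applies with $N=s$. In case (a) we go directly to Step 6.

In case (b), let $\delta$ be a dyadic number close to $H^{-N_1}$, and let $n=H^{N_2}$ and $m=n^{1/30}$. The structural constants $N_2\gg N_1$ are large. Every power of $n$ is negligible compared with $2^{cd}$, and $\exp(n^C)$ is negligible compared with $s^c$.

\medskip\noindent\textbf{Step 1: flat squares.} Let $a>0$ be a small constant, fixed in Step 5. Call a dyadic square $Q$ of side $\delta$ \emph{flat} if
\[
\inf_\gamma\Big(\fint_{9Q}|\mathfrak w-\gamma|^q\Big)^{1/q}\le s\delta^{2-a}.
\]
Let $\Omega'$ be the union of the squares $5Q$ with $Q$ not flat. This set is not random.

Take $\Phi,\Psi$ from a sample of $(U,U')$. We claim that $|\nabla\Phi\circ\Psi|\ge s\delta$ on $\Omega'$, outside a set of area $\delta^c$. Apply Lemma \ref{lem:pot} to discs $D$ of radius $t=\delta^{1-a/8}$. All but a proportion $\delta^c$ of them have $e(D)\le st^2\delta^{-a/8}$. Also $\diam\Psi(B(x,20\delta))\le t/2$ outside a set of area $\delta^c$. If $|p_D|\le st\delta^{-a/4}$, then $\Phi$ has $BMO(D)$ norm at most $Cs\delta^{2-a/2}$. By Proposition \ref{prop:profile}(2), every $Q$ with $\Psi(9Q)\subset D$ is then flat. Otherwise $|\nabla\Phi|\ge|p_D|/2\ge s\delta$ outside a proportion $\delta^c$ of $D$. This proves the claim.

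\medskip\noindent\textbf{Step 2: descent to the wavelength.} Call a dyadic square $Q$ \emph{steep of height $N$} if $\mathsf n_{R_0}(Q)\le N$, and if $\mathsf n_3(Q')\ge\delta^{5/4}N$ for all but a proportion $\delta^{c_3}$ of its dyadic subsquares $Q'$ of side $\delta l_Q$. Here $c_3$ is a small structural constant.

Suppose that Proposition \ref{prop:profile} has been applied with a parameter $N\ge\delta^{-C}$ and with $M\le NH^2$. Use Corollary \ref{cor:index} at the scales $r\approx N^{-c_4}$ and $\delta r$, with $c_4$ small. By the $A_\infty$ property, all but a proportion $\frac12\delta^{c_3}$ of the subsquares $Q'$ of a square $Q$ of side $r$ satisfy $\diam\Psi(Q')\ge\delta^{9/8}\diam\Psi(Q)$. Hence, outside a set of area $\delta^c$, every point with $|\nabla\Phi\circ\Psi|\ge\delta N$ lies in a steep square of side $r$, of height between $\delta^2rN$ and $\delta^{-2}rN$.

Conversely, let $Q$ be steep of height $N$, with $C\lambda l_Q^2\le N$. Rescale it to unit size, normalize $W$, and apply the proposition with $V=0$ and $M=N$. Corollary \ref{cor:index} at the scale $\delta$ shows that $|\nabla\Phi\circ\Psi|\ge\delta N$ outside a proportion $\delta^c$ of $Q$. So the construction can be repeated inside $Q$.

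Starting from Step 1, we iterate until the height falls in $[n^{1/2},n]$. This takes at most $CH$ steps. Each step changes the ratio of height to side by a factor between $\delta^2$ and $\delta^{-2}$. In particular the condition $C\lambda l_Q^2\le N$ holds throughout. The final squares are disjoint, cover $\Omega'$ up to area $\delta^c$, and belong to generations within $H^2$ of $\log_2s$. We keep those $Q$ for which all squares of the same generation meeting $R_0Q$ are good, and call them \emph{boxes}. By (b), they still cover $\Omega'$ up to area $\delta^c$.

Let $Q$ be a box of height $N$. Continuing the descent for a bounded number of steps, we find that all but a proportion $\delta^c$ of the points $x\in Q$ satisfy
\begin{equation}\label{eq:dbl}
W(x)\le C\osc_{B(x,r_1)}U,\qquad r_1=N^{-0.97}l_Q.
\end{equation}

\medskip\noindent\textbf{Step 3: the shape of $W$ in a box.} Rescale a box $Q$ of height $N$ to unit size. Near $Q$, the map $U$ differs from an exact vector solution by at most $s^{-1/2}\sup_QW$. Let $v$ be a Gaussian combination of the components of this solution.

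By goodness, $\omega_B\approx\omega_Q$ for all discs near $Q$ of radius at least $N^{-C}$. So Lemma \ref{lem:iso} applies to $v$ with $\sigma=\omega A/\omega_Q$ and $\varrho=N^{-C}$. The function $\partial_wv$ is holomorphic, and the logarithm of its modulus has mean oscillation at most $CN$. By Lemma \ref{lem:pot}, all but a proportion $N^{-c}$ of the subsquares $Q'$ of side about $N^{-0.7}$ have the following property. On $\Psi(10Q')$, the function $\partial_wv$ has no zeros, and $\log|\partial_wv|$ is within $C$ of an affine function of oscillation at most $N^{0.31}$. Let $\mathfrak p$ be this affine function composed with $\Psi$. We discard the $Q'$ with $10Q'\not\subset Q$.

Take $r_0=N^{-C}$ so small that $\mathfrak p$ oscillates by at most $1$ at this scale. There are only polynomially many squares of side $r_0$, so we may choose $v$ to have a typical size on all of them. Then
\[
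N^{-C}e^{\mathfrak p(x)}\le\osc_{B(x,r)}U\le N^Ce^{\mathfrak p(x)},\qquad x\in5Q',\quad r\approx r_0.
\]

Make a linear change of variables so that $\mathbf a(Q)$ is scalar. Let $\bar U$ be the mollification of $U$ at a scale $N^{-C'}r_0$, with $C'$ large, and put
\[
\psi=\tfrac12\log\big(|\partial\bar U|^2*\eta_{r_0}\big).
\]
By H\"older continuity, $U-\bar U$ is negligible and $\psi=\mathfrak p+O(\log N)$. By Lemma \ref{lem:hom}(2), $\partial\bar U$ is holomorphic up to a relative error $N^C2^{-cd}$ in $C^2$. The logarithm of the norm of a holomorphic map into a Hilbert space is subharmonic. Hence $\Delta\psi\ge-1$, and $|\Delta\psi|(3Q')\le CN^{0.31}$.

Cover $Q'$ by the discs $\frac14D$, where the $D$ have radius $N^{-0.87}$ and bounded overlap. By Lemma \ref{lem:pot}, all but a proportion $N^{-c}$ of them have $e(D)\le N^{-0.01}$. We keep those in which, in addition, \eqref{eq:dbl} fails on a proportion at most $\delta^c$. On such a disc there is an affine function $P$, of slope $k$, such that $\psi\le P+1$ and $\psi-P$ has mean at least $-1$ on each subdisc of radius $r_0$. Since $\bar U$ is almost harmonic,
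\begin{equation}\label{eq:osc}
\osc_{B(x,r)}U\approx re^{P(x)}\qquad\text{if }B(x,2r)\subset D\text{ and }Cr_0\le r\le1/k.
\end{equation}
In particular $W\ge cre^P$ on a fixed proportion of each of these discs. Comparing with \eqref{eq:dbl} gives $k\ge c/r_1$. Thus $P$ oscillates by at least $cN^{0.1}$ on $D$. Next, use \eqref{eq:dbl} at a point where $P$ is much lower than on $\frac12D$, and sum \eqref{eq:osc} along segments. This gives $W\le Ce^P/k$ on $\frac12D$.

We may therefore cover $\frac14D$ by discs of radius $m/(8k)$, and summarize as follows. There is a family of ellipses with bounded overlap, each of which becomes $B_m$ after an affine change of variables of bounded distortion. After multiplying $W$ by a constant,
\begin{equation}\label{eq:wave}
\sup_{B(x,1)}W\approx e^{x_1},\qquad x\in B_{2m}.
\end{equation}
The sets corresponding to $B_{m/8}$, which we call \emph{cores}, cover $\Omega'$ up to area $\delta^c$.

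\medskip\noindent\textbf{Step 4: adding plane waves.} Work in the coordinates of \eqref{eq:wave}, with $M$ rescaled accordingly. By Corollary \ref{cor:lower}, the function $We^{-x_1}$ satisfies the hypothesis on $\mu$ in Lemma \ref{lem:core}. Also
\begin{equation}\label{eq:remez}
|\{W\le te^{x_1}\}\cap B_m|\le Ct^c|B_m|.
\end{equation}

Let $F$ be either of the functions $\chi(x/m)e^{x_1}\cos x_2$ and $\chi(x/m)e^{x_1}\sin x_2$. Here $\chi=1$ on $B_{1/4}$ and $\chi=0$ outside $B_{1/2}$. Let $\tilde F$ minimize
\[
\int_{B_m}\big(\tfrac12A\nabla\tilde F\cdot\nabla\tilde F+m^{-1/2}W|\tilde F-F|\big)\,d\omega
\]
with zero boundary values. Then $\cL\tilde F\in m^{-1/2}W\operatorname{sign}(\tilde F-F)$.

Let $E=\max|\tilde F-F|e^{-x_1}$. We claim that $E\le C/m$. By Lemma \ref{lem:hom}(2), $F$ is within $Ce^{x_1}/m$ of a solution $v$ on each unit disc. Let the maximum be attained at $x^0$, say with $\tilde F>F$. Near $x^0$, the function $z=(\tilde F-v-Ce^{x_1^0}/m)^+$ satisfies $\cL z\ge m^{-1/2}W1_{\{z>0\}}$. If $E\le cm^{-1/2}$, then Lemma \ref{lem:core}(1) with a small fixed radius $r$ gives
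\[
E-C/m\le(1-c)e^{2r}E,
\]
and so $E\le C/m$. Now replace $F$ by $tF$ with $0\le t\le1$. The minimizer depends continuously on $t$, and $E=0$ for $t=0$. This proves the claim.

Lemma \ref{lem:core}(2), applied to $|\tilde F|$, shows that $\tilde F=0$ near $\partial B_m$. So its extension by zero satisfies $|\cL\tilde F|\le m^{-1/2}W$. Let $U''$ consist of all the functions $Mm^{1/2}\tilde F$. Then $|\cL U''|\le CMW$. In the rescaled units $Mm^{1/2}\le s^{-1/2}$, so \eqref{eq:remez} gives $|U''|\le s^{-1/4}W$ outside a set of area $s^{-c}$. By \eqref{eq:floor} and \eqref{eq:Gamma}, $(U,U',U'')$ is a field.

We show that, for this field, the measures $\nu_S$ can be chosen so that
\begin{equation}\label{eq:gain}
\E\nu(\Omega')\le M\delta^c.
\end{equation}
Let $\mathcal G$ be the set of points of the cores where $r_W\ge m^{-1/4}$. By \eqref{eq:remez} and H\"older continuity, it fills all but a proportion $m^{-c}$ of them. Thus $\int_{\Omega'\setminus\mathcal G}\mathsf D\le C\delta^c$. It remains to gain a power of $m$ on $\mathcal G$. There are three ranges of scales.

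If $l_S<m^{-1/2}$, only small cells contribute on $\mathcal G$, and \eqref{eq:noise} gives the gain.

Suppose that $m^{-1/2}\le l_S\le m^{1/10}$ and that $4S$ meets a core. Choose $y$ in \eqref{eq:small} at vertical distance about $\min(1,l_S)$ from $x_S$. The two plane waves give $\sigma\ge cMm^{1/2}\min(1,l_S)W(x_S)$. So $b/\sigma\le C\Gamma_*m^{-3/10}$. For these cells we spread $\pi^*(S)^2$ uniformly, and \eqref{eq:small} gives the gain.

Finally, let $S$ be any other large cell. At the points $x\in\mathcal G\cap2S$ we have $l_S>m^{1/10}$, and \eqref{eq:wave} gives
\[
W(x)\le m^{-1}\fint_{B(x,m^{1/10}/2)}W.
\]
Therefore $\sup_SW\le C\fint_{3S}(1_{\mathcal G^c}+m^{-1})W$. So we may multiply \eqref{eq:large} by $m^{-1}$ on $\mathcal G$. This proves \eqref{eq:gain}.

\medskip\noindent\textbf{Step 5: removal of the flat squares.} From now on, $\Phi$ and $\Psi$ come from a sample of the new field with $\nu(\Omega')\le CM\delta^c$. Take a smooth partition of unity $(\chi_Q)$ in $w$, adapted to the sets $\Psi(3Q)$ with $l_Q=\delta$. Let $\chi\ge0$ be a test function.

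If $Q$ is not flat, apply Proposition \ref{prop:profile}(1) to $\chi\chi_Q$. If $Q$ is flat, then Proposition \ref{prop:profile}(2) and the $A_\infty$ property show that $\Phi$ has mean oscillation at most $Cs\delta^{2-a}$ on $\Psi(9Q)$. Hence
\[
\Big|\int\Phi\Delta(\chi\chi_Q)\Big|\le Cs\delta^{2-a}\Big(\inf_{\Psi(Q)}\chi+\delta^c\|\chi\|_{C^2}\Big).
\]
By Lemma \ref{lem:pot}, we also have
\[
\int_{\Psi(Q)}|\nabla\Phi|\le C\delta^c\big(s\delta^{2-a}+|\Delta\Phi|(\Psi(9Q))\big).
\]
Summing over $Q$, we see that Lemma \ref{lem:X} applies with the measure $C\Psi_*(1_{\Omega'}\nu)$ and with
\[
\Lambda=Cs\delta^{-a},\qquad T=\delta^c,\qquad\beta=Cs\delta^{2-a}\sum_{Q\text{ flat}}\frac{1_{\Psi(Q)}}{|\Psi(Q)|}.
\]
The exponent in $T$ does not depend on $a$. We fix $a$ so small that $\Lambda T^c\le s\delta^{c'}$. For large $N_1$, it follows that
\begin{equation}\label{eq:final}
\int\Phi\Delta\chi\ge-\kappa s\|\chi\|_{C^2},\qquad\kappa=\delta^c.
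\end{equation}

\medskip\noindent\textbf{Step 6: conclusion.} In case (a), Proposition \ref{prop:profile}(1) gives \eqref{eq:final} directly, with $\kappa=C/H$. In both cases, put $t=\kappa^{1/10}$. Then $\Delta(\Phi*\eta_t)\ge-o(s)$. By Proposition \ref{prop:profile}(2), $\Phi*\eta_t\le o(s)$ everywhere, and $\Phi*\eta_t\le-s/5$ on $\Psi(B_{1/2})$. The maximum principle gives $\Phi*\eta_t\le-2\theta s$ on $\Psi(B_{R_1})$.

Let $x\in B_{R_1}$. We may use Proposition \ref{prop:profile}(3) with the nonrandom radius $r=Ct^c$. Then $\E X(x,r)\le CMr+s^{1-c}=o(s)$, provided $N_1$ is large in case (b). Choosing the sample so that $X(x,r)\le\theta s$ as well, we obtain $W(x)\le e^{-\theta s}$. \qed

\section{Null controllability}

Write $L=-\Delta_\omega$, and let $E_\lambda$ be the span of the eigenfunctions with eigenvalues at most $\lambda$. Normalize $\omega(\Omega)=1$. The heat kernel bounds give $\|u\|_\infty\le C\lambda\|u\|_{L^2_\omega}$ for $u\in E_\lambda$ and $\lambda\ge1$.

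Flatten $\partial\Omega$ locally by bi-Lipschitz maps, and reflect oddly or evenly according to the boundary condition. We obtain finitely many charts covering $\overline\Omega$ in which $\cL u=-\rho Lu$. Here $\rho\approx1$, and $\cL$ has a real symmetric matrix and an $A_2$ weight, which we extend to the plane by further reflections.

There is $R_1$, depending on the charts, with the following property. For small $h$, every point of $\overline\Omega$ is reached from $O$ by a chain of at most $C/h$ coordinate discs of radius $h$. The first disc lies in a fixed compact subset of $O$. Each later disc, viewed as a subset of $\overline\Omega$, lies in the $R_1$-fold dilate of the preceding one.

\subsection{Proof of Theorem \ref{thm:low}}
Normalize $\|u\|_{L^2_\omega}=\lambda^{-2}$, so that $\|F(L)u\|_\infty\le\frac1{10}\sup|F|$ for large $\lambda$. Let $h\approx C_2/\log\lambda$ be dyadic, with $C_2$ large, and let $\lambda^{1-\eps/2}\le s\le\lambda^{1-\eps/8}$.

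\medskip\noindent\textbf{Step 1.} Suppose that $|e^{itL}u|\le e^{-s}$ on a disc $B$ of radius $h$ for $|t|\le\tau$. Let $M=sH^2$ if the operator obtained by rescaling $B$ to unit size is homogeneous at frequency $s$, and let $M=s/H$ otherwise. We claim that
\begin{equation}\label{eq:step}
|e^{itL}u|\le e^{-\theta s/2}\quad\text{on }R_1B,\qquad|t|\le\tau-\tau',\quad\tau'=Ch^2s/M.
\end{equation}

Let $k=2\lceil s\rceil$ and $\mu\in[-\lambda,2\lambda]$. Set
\[
F_j(z)=e^{-j}y^j\Big(\frac{\sin y}y\Big)^k,\qquad y=\frac{(z-\mu)\tau'}k,\qquad0\le j\le k.
\]
Each $F_j$ is the Fourier transform of a measure on $[-\tau',\tau']$ of total variation at most $e^{-j}$. Moreover $(z-\mu)F_j=(ek/\tau')F_{j+1}$ for $j<k$. Let $U_0$ consist of the real and imaginary parts of the functions $\frac12F_j(L)e^{itL}u$. Then $|U_0|\le1$ everywhere, $|U_0|\le e^{-s}$ on $B$, and
\[
|(L-\mu)U_0|\le(ek/\tau')|U_0|+\lambda e^{-k}.
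\]
After rescaling, Theorem \ref{thm:three} applies with $V_0=h^2\mu\rho$. It gives $|F_0(L)e^{itL}u|\le2e^{-\theta s}$ on $R_1B$.

Since $k/\tau'\le\lambda/10$, we have $\int_{-\lambda}^{2\lambda}F_0(z)\,d\mu=I+O(\lambda e^{-k})$ for $z\in[0,\lambda]$, where $I\ge1$ does not depend on $z$. Integrating in $\mu$ proves \eqref{eq:step}.

\medskip\noindent\textbf{Step 2.} Suppose that $|e^{itL}u|\le\exp(-\lambda^{1-\eps/8})$ on the first disc for $|t|\le\tau(\lambda)$. Fix an integer $b$ with $2^{-b}\le\theta/2$. At the $i$-th disc of a chain we use \eqref{eq:step} with $s=2^{j-bi}$, where $2^j\in[\lambda^{1-\eps/4},\lambda^{1-\eps/8}]$. If $C_2$ is large, all these values of $s$ exceed $\lambda^{1-\eps/2}$.

There are $c\log\lambda$ possible values of $j$. By Lemma \ref{lem:hom}(1) and averaging, for one of them homogeneity fails on at most a proportion $C(\log\lambda)^{-1/5}$ of the discs. The total time lost along the chain is then at most
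\[
\frac Ch\,h^2\Big(\frac1{(\log\log\lambda)^2}+\frac{\log\log\lambda}{(\log\lambda)^{1/5}}\Big)\le\tau(\lambda).
\]
Hence $|u|\le e^{-\sqrt\lambda}$ on $\Omega$, contrary to the normalization.

So $|e^{itL}u|$ exceeds $\exp(-\lambda^{1-\eps/8})$ at some point of the first disc, for some $|t|\le\tau(\lambda)$. Its H\"older norm is bounded by a power of $\lambda$. Therefore its $L^2_\omega(O)$ norm is at least $\exp(-C\lambda^{1-\eps/8})$. This proves the theorem with $a=1-\eps/16$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $u\in E_\lambda$ have norm one, and write $\tau=\tau(\lambda)$. The entire function $g(z)=1_Oe^{-zL}u$ satisfies $\|g(z)\|\le e^{3\tau\lambda}$ for $|z|\le3\tau$. Apply the two-constants theorem in this disc, slit along $[0,\tau]$, and use Theorem \ref{thm:low}. Since $\lambda^a\le\tau\lambda$, we get $\sup_{[0,\tau]}\|g\|\ge e^{-C\tau\lambda}$. As $\|g'\|\le\lambda$ on $[0,\tau]$,
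\[
\|u\|^2\le e^{C\tau\lambda}\int_0^\tau\|e^{-tL}u\|^2_{L^2_\omega(O)}\,dt,\qquad u\in E_\lambda.
\]

Let $\tau_j=\tau(2^j)$. By duality, a control acting for a time $\tau_j$ removes the component of the state in $E_{2^j}$. The control and the new state have norm at most $\exp(C\tau_j2^j)$ times that of the old state. We then let the solution evolve freely for a time $C'\tau_j$, which multiplies its norm by at most $\exp(-C'\tau_j2^j)$.

We repeat this for $j=j_0,j_0+1,\dots$, as in \cite{LR}. Since $\tau_{j+1}\le\tau_j$ and $\tau_j2^j\ge2^{j/2}$, for large $C'$ the states tend to zero and the norms of the controls are summable. The total time is at most
\[
C\sum_{j\ge j_0}\frac1{j\log^2j},
\]
which is less than $T$ for large $j_0$. This proves null controllability, and the observability inequality is its dual form. \qed

\subsection{Sharpness of the condition on the weight}\label{sec:sharp}

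\begin{prop}
Theorem \ref{thm:main} fails for a weight that belongs to $A_p(\R^2)$ for every $p>2$.
\end{prop}

\begin{proof}
Take $\omega=|x_1|$ and $\Omega=(-1,1)^2$. Since $\int_0^1dx_1/x_1=\infty$, logarithmic cutoffs in $x_1$ have arbitrarily small energy. So multiplication by $1_{\{x_1>0\}}$ preserves the form domain and commutes with the semigroup. A solution supported in $\{x_1>0\}$ is not observed from an open subset of $\{x_1<0\}$.
\end{proof}

\section{Comparison with related results}\label{sec:comp}

For regular uniformly elliptic coefficients, null controllability is due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}. Jumps across smooth interfaces are treated in \cite{LRR}. Alessandrini and Escauriaza \cite{AE} removed all regularity assumptions in dimension one. In dimension three, Filonov's compactly supported eigenfunction \cite{Fi} rules out such a result for H\"older continuous matrices.

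The literature on degenerate equations concerns particular degeneracies, such as powers of the distance to the boundary; see \cite{CMV} and, for a recent example, \cite{YGZ}. In those works the time derivative carries no weight, so the equation differs from ours and neither result contains the other.

The closest work in method is that of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN} on real solutions of $\Delta u+Vu=0$ in the plane, continued by Le Balc'h and Souza \cite{LBS}. The idea of dividing by a positive solution in perforated nodal domains, and then changing coordinates, is theirs. Lemma \ref{lem:gauge} adapts it to a singular potential and to a weight. Their estimates concern a single real function, and Meshkov's examples \cite{Me} show that they do not carry over to vector-valued functions as they stand.

We have borrowed several other ideas. The proof of Lemma \ref{lem:iso}(3) is Gehring's \cite{Ge}. The compact supports in Lemma \ref{lem:core} go back to Brezis \cite{Br}. Lemma \ref{lem:X} is in the spirit of equations that hold only where the gradient is large \cite{IS}. The matrices $\mathbf a(Q)$ and the use of their subadditivity defect come from homogenization theory \cite{DM,AKM}.

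\section{Case of degenerate elliptic operators with coefficients}\label{sec:coef}

A matrix $A$ and a density $\rho$ were allowed throughout the proofs. We have therefore also shown the following.

\begin{thm}
Let $\omega\in A_2(\R^2)$. Let $A$ be real, symmetric and measurable, and let $\rho$ be measurable, with $K^{-1}\le A,\rho\le K$. Then Theorems \ref{thm:main} and \ref{thm:low} hold for $(\rho\omega)^{-1}\dv(\omega A\nabla)$ on $L^2(\Omega,\rho\omega\,dx)$, with constants depending also on $K$.
\end{thm}

The proof uses nodal sets and the spectral theorem. It does not cover complex, nonsymmetric or time-dependent coefficients.

\end{document}
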